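\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,float,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\M}{\mathcal M}

\title{Beyond Jung: Optimal Estimation under Huber Contamination\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An adversary adds an $\eps$-fraction of outliers to a sample from $N(\mu,I_d)$. For $d=1$, Huber showed in 1964 that the median has the smallest possible worst-case bias, $\Phi^{-1}\big(\frac1{2(1-\eps)}\big)$. For $d>1$, combining one-dimensional estimates loses Jung's constant $\sqrt{2d/(d+1)}$. Gupta, Hopkins and Price proved that this loss is necessary when the inliers only have bounded covariance and the adversary may replace points. Is it necessary in Huber's problem?

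We show that it is not. For every $d$ and every $\eps<1/2$, the minimax error equals its one-dimensional value, and a fully polynomial-time algorithm attains it up to a factor $1+\eta$. The same holds for inliers of bounded covariance. The algorithm also extends beyond means. It learns an arbitrary Gaussian to the optimal total variation error $O(\eps)$ in polynomial time, where the previous algorithm was quasi-polynomial, and it attains error $O(\eps)$ in every well-conditioned exponential family that can be sampled.
\end{abstract}

\section{Introduction}

Robust statistics began with the following problem \cite{huber}. We see samples from $(1-\eps)N(\mu,1)+\eps H$, where $H$ is arbitrary, and want to estimate $\mu$. In the population limit, the median has error at most
\begin{equation}\label{eq:b}
b(\eps):=\Phi^{-1}\Big(\frac1{2(1-\eps)}\Big)=\sqrt{\frac\pi2}\,\eps+O(\eps^2).
\end{equation}
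Here $\Phi$ and $\varphi$ denote the standard normal distribution function and density. No estimator does better, because $(1-\eps)\max\{\varphi(x-b),\varphi(x+b)\}$ is a probability density that is consistent with both $\mu=b$ and $\mu=-b$. This lower bound holds in every dimension.

\paragraph{High-dimensional robust estimation.}
For $d>1$ the known upper bounds do not match \eqref{eq:b}. Tukey's median has error about $2b(\eps)$ for small $\eps$, and breaks down at $\eps=1/3$ \cite{CT}. One can do better by noting that the set of means consistent with the data has diameter at most $2b(\eps)$. By Jung's theorem, its circumcenter has error at most
\[
JUNG_d\cdot b(\eps),\qquad JUNG_d:=\sqrt{\tfrac{2d}{d+1}}.
\]
For small $\eps$, Diakonikolas, Kamath, Kane, Li, Moitra and Stewart \cite{DKK18} approached $\sqrt2\,b(\eps)$ in polynomial time. For unknown covariance they obtained error of the optimal order $O(\eps)$, but in time quasi-polynomial in $1/\eps$.

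Gupta, Hopkins and Price \cite{GHP} studied when Jung's constant can be avoided. They showed that it cannot be if the inliers have covariance at most $\sigma^2I$ and the adversary \emph{replaces} an $\eps$-fraction of them: the optimal error is then $(1+O(\eps))\,JUNG_d\cdot\sigma\sqrt{2\eps}$. They asked which constants polynomial-time algorithms can achieve, and what happens for covariance estimation and regression. We take up these questions for Huber's adversary, who \emph{adds} points.

An \emph{$\eps$-contaminated sample} of size $n$ from $P$ consists of a fixed number $m\ge(1-\eps)n$ of independent draws from $P$, the inliers, and $n-m$ points added by an adversary who has seen them. Conditioned on the number of inliers, a sample from Huber's mixture has this form. With probability $1-\delta$ its outlier fraction is $\eps+O(\sqrt{\log(1/\delta)/n})$, and the excess is negligible at our sample sizes. Our algorithms are given $\eps$. Running times count real arithmetic operations, Gaussian draws and eigendecompositions.

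\paragraph{Our contributions: exact constants.}
Our first result solves Huber's problem in every dimension, efficiently and up to the breakdown point.

\begin{theorem}\label{thm:gauss}
There is a constant $C$ such that the following holds. Let $0<\eps<1/2$ and $0<\eta,\delta<1$, and put $\Gamma=\frac{2}{\eta(1-2\eps)}$. Given an $\eps$-contaminated sample from $N(\mu,I_d)$ of size
\[
n\ \ge\ \Big(\Gamma\log\frac{2d}\eps\Big)^C\cdot\frac{d+\log\frac1\delta}{\eps^2},
\]
an algorithm running in time $\poly(n)$ outputs $\wh\mu$ such that, with probability $1-\delta$,
\[
\|\wh\mu-\mu\|\le(1+\eta)\,\Phi^{-1}\Big(\frac1{2(1-\eps)}\Big).
\]
\end{theorem}

The degree of the polynomial does not depend on $\eta$ or $\eps$. Heavy-tailed inliers behave in the same way, and here the guarantee is deterministic.

\begin{theorem}\label{thm:cov}
Given $x_1,\dots,x_n\in\R^d$, $\sigma>0$, $0<\eps<1/2$ and $0<\eta<1$, one can compute in time $\poly(n,d,1/\eps,\Gamma)$ a point $\wh\mu$ with the following property. If a subset of at least $(1-\eps)n$ of the points has empirical mean $\mu$ and empirical covariance at most $\sigma^2I$, then
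\[
\|\wh\mu-\mu\|\le(1+\eta)\,\sigma\sqrt{\frac{\eps}{1-2\eps}}.
\]
No estimator can replace $1+\eta$ by a constant below $1$, even for $d=1$.
\end{theorem}

A replacement is a deletion followed by an addition, so this also applies to the model of \cite{GHP}.

\begin{corollary}\label{cor:replace}
Suppose that $n$ points have empirical mean $\mu$ and empirical covariance at most $\sigma^2I$, and that at most $\eps n$ of them are replaced. In the same running time one can achieve
\[
\|\wh\mu-\mu\|\le(1+\eta)\,\sigma\sqrt{\frac\eps{1-\eps}}\Big(1+\frac1{\sqrt{1-2\eps}}\Big).
\]
\end{corollary}

For $\eps\le1/3$ this is $(1+O(\eta+\eps+1/d))\,JUNG_d\cdot\sigma\sqrt{2\eps}$. So in high dimension, the robust lower bound of \cite{GHP} is attained in polynomial time.

\paragraph{Our contributions: beyond the mean.}
The same algorithm turns a rough estimate of a natural parameter, with error $O(\sqrt\eps)$, into one with error $O(\eps)$. We give two consequences. Below, $\tilde O$ hides logarithms of the dimension and of $1/\eps$.

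\begin{theorem}\label{thm:tv}
Let $\mu$ and $\Sigma\succ0$ be arbitrary. Given an $\eps$-contaminated sample of size $\tilde O(d^2/\eps^2)$ from $N(\mu,\Sigma)$, one can compute in time $\poly(d/\eps)$ a Gaussian that, with probability $0.9$, is within total variation distance $O(\eps)$ of $N(\mu,\Sigma)$.
\end{theorem}

For $K\ge1$, call a random vector $X$ \emph{$K$-subexponential} if $\E e^{|\inner{u,X}|/K}\le2$ for all unit vectors $u$.

\begin{theorem}\label{thm:exp}
Let $P_\theta(dx)\propto e^{\inner{\theta,x}}\nu(dx)$ be an exponential family on $\R^D$, with $\theta$ in a closed convex set $\Theta$ of diameter $\Delta$. Suppose that each $P_\theta$ has covariance at least $I$ and is $K$-subexponential after centering. Suppose also that we can sample from each $P_\theta$ and project onto $\Theta$.

Let $\eps\le\eps_0(K)$. Given an $\eps$-contaminated sample of size $\tilde O_K(D/\eps^2)$ from $P_\theta$, one can compute in time $O_K(1)\cdot\poly(D,\Delta,1/\eps)$ an estimate with $\|\wh\theta-\theta\|=O_K(\eps)$, with probability $0.9$.
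\end{theorem}

Both errors have the optimal order, since distributions within total variation distance $\eps$ have a common contamination.

\paragraph{Our contributions: a multivariate median.}
The univariate median does not need to know $\eps$, the scale, or the shape of the noise. If we ignore computation, this too carries over to every dimension, and to regression. We use two models, each with a parameter $\mu\in\R^d$.
\begin{itemize}
\item \emph{Location:} $x=\mu+\xi$, where the density of $\xi$ is a nonincreasing function of $\|\xi\|$. Put $F(r)=\Pr[\xi_1<r]$.
\item \emph{Regression:} we observe $(x,y)$ with $y=\inner{\mu,x}+\xi$. Here $x$ is spherically symmetric and almost surely nonzero, and $\xi$ is independent of $x$ with a symmetric unimodal density. Put $F(r)=\Pr[\xi<r|x_1|]$.
\end{itemize}
Neither model assumes any moments.

\begin{theorem}\label{thm:median}
For each of the two models there is a map $\operatorname{med}$ from distributions to $\R^d$ with the following property. For every $P$ in the model, every $\eps<1/2$ and every $H$,
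\[
\big\|\operatorname{med}\big((1-\eps)P+\eps H\big)-\mu\big\|\le F^{-1}\Big(\frac1{2(1-\eps)}\Big).
\]
No estimator has smaller worst-case error, even if it knows $\eps$ and everything about $P$ except $\mu$.
\end{theorem}

For standard Gaussian design and noise, the minimax bias of regression is therefore $\tan\frac{\pi\eps}{2(1-\eps)}$ in every dimension.

\paragraph{Summary.}
When outliers are added, neither high dimension nor polynomial running time increases the minimax bias of mean estimation, for Gaussian or bounded-covariance inliers. The restriction to added outliers matters. With replacements, Jung's constant is necessary under a covariance bound \cite{GHP}. For Gaussians, statistical query algorithms then need superpolynomial time to reach error $o(\eps\sqrt{\log(1/\eps)})$ \cite{DKS}.

\subsection{Related Work}

\paragraph{Minimax bias.}
He and Simpson \cite{HS} developed the two-point lower bound for general models. Projection estimators come within a factor of about two of it, for location \cite{AY} and for regression \cite{MY}. Those estimators are affine equivariant, whereas our exact constants for Gaussian and spherical data require the scatter matrix to be known, at least up to scale. The median of slopes has minimax bias for regression with one coefficient \cite{MYZ}. Minimax rates up to constant factors are known in high dimension \cite{CGR}, including near the breakdown point \cite{PN}. We know of no earlier exact solution for $d>1$.

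\paragraph{Efficient algorithms.}
Error $O(\eps)$ with a large constant is attainable in near-linear time for Gaussian means and linear regression \cite{DKPP}. For general Gaussians, the polynomial-time algorithms we know of lose logarithmic factors in the error \cite{DKK16,DKK17}, and the algorithm of \cite{DKK18} is quasi-polynomial. The hypotheses of Theorem~\ref{thm:exp} follow \cite{DKSS}, which obtains error $O(\eps\log\frac1\eps)$, also against replacements, and applies it to Ising models. Under a covariance bound, \cite{CSS} uses sum-of-squares to reach the optimal rate near $\eps=1/2$, up to a constant factor. For heavy tails without contamination, the Gaussian constant asked for in \cite{GHP} has recently been attained when $d\ll\log\frac1\delta\ll n$; see Rubtsov \cite{Rub} and the concurrent work of Lee, Mathashery, Valiant and Wang discussed there.

\paragraph{Borrowed ideas.}
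Descent along a direction found by a semidefinite program comes from \cite{CDG,CFB}, and regret minimization is used for robust estimation in \cite{HLZ}. The normalization $xx^\top/x^\top Mx$ is Tyler's \cite{Tyler}. As $\eps\to0$, our Gaussian inequality reduces to the estimate behind the $\pi/2$ theorem for semidefinite relaxations \cite{Nes}. The Voronoi argument in Appendix~\ref{app:geometry} is known in convex geometry \cite{Lin,BS,AK}. The new ingredient in the algorithms is the family of tests described next.

\section{Proof Overview}

\subsection{Avoiding Jung's Constant}

\paragraph{Testing many candidates at once.}
Let $Q$ be the observed distribution. Since outliers are only added, the true $P$ satisfies $\E_Q\psi\ge(1-\eps)\E_P\psi$ for every function $\psi\ge0$. Suppose the set of consistent means has circumcenter $0$ and circumradius $R$. Then there is a random unit vector $u$, with $\E u=0$, such that $Ru$ is always a consistent mean. If we can choose functions $\psi_u\ge0$ with $\E_u\psi_u(x)=1$ for all $x$, then
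\begin{equation}\label{eq:budget}
1\ \ge\ (1-\eps)\,\E_u\,\E_{x\sim N(Ru,I)}\,\psi_u(x).
\end{equation}
When $u=\pm e_1$, we can take $\psi_u$ to be twice the indicator of $\inner{u,x}>0$. This gives $1\ge(1-\eps)\,2\Phi(R)$, that is, $R\le b(\eps)$. We want the same conclusion for every law of $u$.

\paragraph{A test that is a square.}
Let $M=\E uu^\top$ and take
\begin{equation}\label{eq:ideal}
\psi_u(x)=\frac12\Big(1+\frac{\inner{u,x}}{\sqrt{x^\top Mx}}\Big)^2 .
\end{equation}
These functions are nonnegative and average to $1$. For $u=\pm e_1$ they are the halfspace tests above. Lemma~\ref{lem:gauss} shows that this is their worst case: the double expectation in \eqref{eq:budget} is always at least $2\Phi(R)$.

\subsection{Polynomial Time}

The test \eqref{eq:ideal} is quadratic in $u$, and depends on the other candidates only through $M$. So if the true mean lies far from our current guess, in direction $u$, each choice of $M$ yields a computable inequality
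\[
\inner{g,u}+\inner{A,uu^\top-M}\ge\gamma>0 .
\]
We choose a sequence of matrices $M$ by online gradient ascent. The average of the second term is then the regret against $uu^\top$, which is small. Hence the average of the vectors $g$ has positive inner product with $u$, and a short step along it moves us closer to the mean.

\subsection{Beyond the Mean}

A small exponential tilt of a centered law $P_0$ has density at least $1+\inner{\theta,x}-O(\|\theta\|^2)$, by convexity of the exponential. A one-sided bound is enough, because our tests are nonnegative. For $u=\theta/\|\theta\|$, the linear term raises the expectation of $\psi_u$ by $\Omega(\|\theta\|)$, while contamination lowers it by only $O(\eps)$. So we keep making progress until the error is $O(\eps)$.

\section{Proof Details -- Gaussian Mean}

We now prove Theorem~\ref{thm:gauss}. The other theorems are proved in the appendices.

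\subsection{Quadratic Tests}

Let $\M=\{M\succeq0:\operatorname{tr}M=1\}$, which has Frobenius diameter at most $\sqrt2$. Given $M\in\M$, a unit vector $u$ and a regularizer $\lambda>0$, we use the following functions of $x$ throughout:
\[
t=\inner{u,x},\qquad q=x^\top Mx,\qquad w=\sqrt{\lambda^2+q},\qquad
\psi=\frac12\Big(1+\frac tw\Big)^2+\frac{\lambda^2}{2w^2}.
\]
They satisfy
\begin{equation}\label{eq:psi}
0\le\psi\le\frac32+\frac{t^2}{\lambda^2},\qquad
\psi(x)-1=\Big\langle\frac xw,\,u\Big\rangle+\Big\langle\frac{xx^\top}{2w^2},\,uu^\top-M\Big\rangle .
\end{equation}

\begin{lemma}[Gaussian Inequality]\label{lem:gauss}
Let $Z\sim N(0,I_d)$, $R\ge0$ and $\lambda\le1$. Define
\[
B(M)=e^{-R^2/2}\,\E\Big[e^{Rw(Z)}\frac{ZZ^\top}{2w(Z)^2}\Big].
\]
For every unit vector $u$ and every $M\in\M$,
\[
\E\,\psi(Z+Ru)\ \ge\ 2\Phi(R)+\inner{B(M),uu^\top-M}-\lambda Re^{2R}.
\]
\end{lemma}

\begin{proof}
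We have $\E\psi(Z+Ru)=e^{-R^2/2}\,\E[e^{Rt(Z)}\psi(Z)]$, and we may replace $e^{Rt}\psi$ by its even part. With $y=|t|/w$, the even part is
\[
\Big(\frac{1+y^2}2+\frac{\lambda^2}{2w^2}\Big)\cosh(Rwy)+y\sinh(Rwy)
=e^{R|t|}+(y^2-1)\,h(y)+\frac{\lambda^2}{2w^2}\cosh(Rwy),
\]
where
\[
h(y)=\frac{\cosh(Rwy)}2+\frac{\sinh(Rwy)}{1+y}.
\]
For fixed $w$, the function $h$ is nondecreasing on $[0,\infty)$, since $\sinh(Rwy)/y$ and $y/(1+y)$ are. Therefore
\[
(y^2-1)\,h(y)\ge(y^2-1)\,h(1)=\frac{t^2-q-\lambda^2}{w^2}\cdot\frac{e^{Rw}}2 .
\]
Using $\cosh\ge1$, the even part is at least
\[
e^{R|t|}+\frac{e^{Rw}}{2w^2}(t^2-q)-\frac{\lambda^2}{2w^2}\big(e^{Rw}-1\big).
\]
Take expectations and multiply by $e^{-R^2/2}$. The first term gives $2\Phi(R)$, and the second gives $\inner{B(M),uu^\top-M}$. The subtracted term is at most $\lambda Re^{Rw}$, because $e^{Rw}-1\le Rwe^{Rw}$ and $w\ge\lambda$. Finally, $w$ is $1$-Lipschitz and $\E w(Z)\le\sqrt{1+\lambda^2}\le2$, so Gaussian concentration gives
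\begin{equation}\label{eq:mgf}
\E e^{sw(Z)}\le e^{2s+s^2/2}\qquad(s\ge0).
\end{equation}
Applying this with $s=R$ finishes the proof.
\end{proof}

Call a finite multiset \emph{$(\lambda,\gamma)$-typical for $P$} if, for all unit $u$ and all $M\in\M$, the average of $\psi$ over it is at least $\E_P\psi-\gamma$. The next lemma, proved in Appendix~\ref{app:typical}, lets us reuse one sample throughout.

\begin{lemma}[Typical Samples]\label{lem:typical}
Let $X\in\R^D$ be $K$-subexponential, let $0<\gamma<1$, and let $X_1,\dots,X_m$ be independent copies of $X$, where
\[
m\ge\poly\Big(K,\,1+\frac1\lambda,\,\log\frac{2D}\gamma\Big)\cdot\frac{D+\log\frac1\delta}{\gamma^2}.
\]
With probability $1-\delta$, the following holds for all $D\times D$ matrices $W$ and vectors $v$ with $\|W\|_{\rm op},\|v\|\le K$: the points $WX_i+v$ are $(\lambda,\gamma)$-typical for the law of $WX+v$.
\end{lemma}

\subsection{Shrinking a Confidence Ball}

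\begin{algorithm}[H]
\caption{\textsc{Shrink}}
\textbf{Input parameters:} A radius $R$, margins $0<\beta\le1/2$ and $\gamma>0$, and an oracle that maps $M\in\M$ to a vector $g$ and a symmetric matrix $A$ with $\|g\|,\|A\|_F\le L$.
\begin{enumerate}
\item Set $k=\lceil8L^2/\gamma^2\rceil$, $h=\gamma/(2L^2)$ and $\alpha=\min\{\beta/2,\gamma/(4L)\}$. Pick any $M_1\in\M$.
\item For $j=1,\dots,k$, query $M_j$ to get $(g_j,A_j)$, and let $M_{j+1}$ be the Frobenius projection of $M_j+hA_j$ onto $\M$.
\item Return $z=\frac{\alpha R}{L}\,\bar g$, where $\bar g=\frac1k\sum_jg_j$.
\end{enumerate}
\end{algorithm}

\begin{lemma}[Progress]\label{lem:shrink}
Let $\|v\|\le R$. Suppose that either $\|v\|\le(1-\beta)R$, or $u=v/\|v\|$ satisfies
\begin{equation}\label{eq:oracle}
\inner{g_j,u}+\inner{A_j,uu^\top-M_j}\ge\gamma\qquad\text{for all }j.
\end{equation}
Then $\|v-z\|\le(1-\alpha^2/2)R$.
\end{lemma}

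\begin{proof}
We have $\|z\|\le\alpha R$, so in the first case $\|v-z\|\le(1-\alpha)R$. In the second case we use the usual analysis of online gradient ascent \cite{Zin}. Since $uu^\top\in\M$,
\[
\|M_{j+1}-uu^\top\|_F^2\le\|M_j-uu^\top\|_F^2-2h\inner{A_j,uu^\top-M_j}+h^2L^2 .
\]
Summing gives $\frac1k\sum_j\inner{A_j,uu^\top-M_j}\le\frac1{hk}+\frac{hL^2}2\le\frac\gamma2$. By \eqref{eq:oracle}, $\inner{\bar g,u}\ge\gamma/2$. Since $\|v\|\ge R/2$,
\[
\|v-z\|^2\le R^2\Big(1-\frac{\alpha\gamma}{2L}+\alpha^2\Big)\le R^2(1-\alpha^2).\qedhere
\]
\end{proof}

\subsection{Final Estimator}

Write $b=b(\eps)$. For a small absolute constant $c$, set
\[
R=(1+\eta)b,\qquad\gamma=\frac{2(1-\eps)\Phi(R)-1}5,\qquad\lambda=\frac\gamma{Re^{2R}},\qquad\beta=\frac{c\gamma\lambda^2}{(1+R)^3},
\]
and let $\Lambda=\sqrt d+\sqrt{2\log(8n/\delta)}$. The bound $L$, which determines $\alpha$, is fixed in the proof.

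\begin{algorithm}[H]
\caption{\textsc{GaussianMeanEstimator}}
\textbf{Input parameters:} Samples $x_1,\dots,x_n$, and $\eps,\eta,\delta$.
\begin{enumerate}
\item Let $a$ be the coordinatewise median and $\rho=\sqrt d\,\Lambda$. Draw independent $Z'_1,\dots,Z'_n\sim N(0,I_d)$.
\item While $\rho>R$:
\begin{enumerate}
\item Put $s=\rho/R$ and $y_i=(x_i-a+\sqrt{s^2-1}\,Z'_i)/s$. Reset to $0$ each $y_i$ of norm above $R+2\Lambda$.
\item Let $z$ be the output of \textsc{Shrink} with parameters $R,\beta,\gamma$ and the oracle
\[
g=\frac1n\sum_i\frac{y_i}{w(y_i)},\qquad A=\frac1n\sum_i\frac{y_iy_i^\top}{2w(y_i)^2}-(1-\eps)\wh B(M),
\]
where $\wh B(M)$ is a Monte Carlo estimate of $B(M)$ with Frobenius error at most $\gamma/2$.
\item Update $a\leftarrow a+sz$ and $\rho\leftarrow(1-\alpha^2/2)\rho$.
\end{enumerate}
\item Return $a$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
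\emph{Parameters and running time.} From \eqref{eq:b} and $1-\Phi(b)\le\frac12e^{-b^2/2}$, we get $b\ge\eps$ and $e^{b^2/2}\le1/(1-2\eps)$. Thus $e^{R^2}\le\Gamma^8$. Also
\[
R\ \ge\ 5\gamma=2(1-\eps)\big(\Phi(R)-\Phi(b)\big)\ \ge\ \eta b\,\varphi(2b).
\]
It follows that $\gamma\ge\eps\,\Gamma^{-O(1)}$ and $\Gamma^{-O(1)}\le\lambda\le1$.

By \eqref{eq:mgf} and Cauchy--Schwarz, each entry of the random matrix defining $B(M)$ has second moment at most $\Gamma^{O(1)}$. So entrywise median-of-means computes $\wh B(M)$ in polynomial time. We may take $L=\poly(\Gamma,\Lambda)$. The number of rounds $J$ and the number of oracle calls are then $\poly(\Gamma,\Lambda,1/\eps)$.

\emph{The good event.} Write the inliers as $x_i=\mu+Z_i$. We condition on three events, which together have probability at least $1-\delta$.
\begin{itemize}
\item All $Z_i$ and $Z'_i$ have norm at most $\Lambda$.
\item All Monte Carlo estimates have the stated accuracy.
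\item For each of the $J$ values of $s$, and every $\|v\|\le R$, the points $(Z_i+\sqrt{s^2-1}\,Z'_i)/s+v$, with $i$ ranging over the inliers, are $(\lambda,\gamma)$-typical for $N(v,I)$.
\end{itemize}
The values of $s$ do not depend on the data. So the third event follows from Lemma~\ref{lem:typical}, with $K=\max\{2,R\}$ and failure probability $\delta/(4J)$. The assumed sample size suffices for this.

\emph{The invariant.} We show that $\|\mu-a\|\le\rho$ throughout, which proves the theorem. It holds initially because the inliers are a strict majority, so each coordinate of $a$ is within $\Lambda$ of that of $\mu$.

In a given round let $v=(\mu-a)/s$, so that $\|v\|\le R$. No inlier is reset, and the inliers $y_i$ are typical for $N(v,I)$. By Lemma~\ref{lem:shrink}, it suffices to check \eqref{eq:oracle} for $u=v/\|v\|$ when $\|v\|>(1-\beta)R$. For $0\le r\le R$, \eqref{eq:psi} gives
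\[
\Big|\frac{d}{dr}\E\psi(Z+ru)\Big|=\big|\E[\inner{u,Z}\psi(Z+ru)]\big|=O\Big(\frac{1+R^2}{\lambda^2}\Big).
\]
By the choice of $\beta$, therefore, $\E\psi(Z+v)\ge\E\psi(Z+Ru)-\gamma$. Now drop the outliers, on which $\psi\ge0$, and apply typicality and Lemma~\ref{lem:gauss}:
\begin{align*}
\frac1n\sum_i\psi(y_i)&\ge(1-\eps)\big(2\Phi(R)+\inner{B(M),uu^\top-M}\big)-3\gamma\\
&=1+2\gamma+(1-\eps)\inner{B(M),uu^\top-M}.
\end{align*}
Replacing $B$ by $\wh B$ costs at most $\gamma$. By \eqref{eq:psi}, the resulting inequality is \eqref{eq:oracle}.
\end{proof}

\section{Open Questions}
\begin{itemize}
\item Our running times are large polynomials. Can the exact constants be reached in near-linear time, or the estimator of Theorem~\ref{thm:median} be approximated efficiently?
\item Theorem~\ref{thm:tv} is optimal up to a constant factor. What is the exact minimax error when the covariance is unknown?
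\item What is the exact minimax error under replacements, for fixed $\eps$ and large $d$?
\end{itemize}

\appendix

\section{Inliers with Bounded Covariance}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
Rescale so that $\sigma=1$, and let $G$ be a subset as in the statement. The algorithm will not depend on $G$. Set
\[
R_0=(1+\eta)\sqrt{\frac\eps{1-2\eps}},\qquad\gamma=\frac{\eta\eps(1-2\eps)}4,\qquad\beta=\frac\gamma2 .
\]
We maintain $a$ and $R$ with $\|\mu-a\|\le R$, and return $a$ once $R\le R_0$. Every point of $G$ is within $\sqrt n$ of $\mu$, so we can start from the coordinatewise median and $R=\sqrt{nd}$.

In each round let $y_i=x_i-a$, and reset to $0$ each $y_i$ of norm above $2\sqrt{nd}$. This does not affect $G$. Take $\lambda=(1+R^2)/R\ge2$ and use the test $\chi=(\lambda+t)^2/w^2$. It is nonnegative, and
\[
\chi(y)-1=\Big\langle\frac{2\lambda y}{w^2},\,u\Big\rangle+\Big\langle\frac{yy^\top}{w^2},\,uu^\top-M\Big\rangle .
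\]
Run \textsc{Shrink} with the oracle that averages $2\lambda y/w^2$ and $yy^\top/w^2$ over all the $y_i$. Here $L=\poly(n,d)$. Then update $a\leftarrow a+z$ and $R\leftarrow(1-\alpha^2/2)R$.

We must check \eqref{eq:oracle} when $v=\mu-a$ has norm above $(1-\beta)R$. Let $u=v/\|v\|$. The inequality $p^2/r\ge2p-r$, with $p=1+t/\lambda$ and $r=1+q/\lambda^2$, gives
\[
\chi\ge1+\frac{2t}\lambda-\frac q{\lambda^2}.
\]
Over $G$, the average of $t$ is at least $(1-\beta)R$, and the average of $q$ is at most $1+R^2$. So the average of $\chi$ over $G$ is at least $1+(1-2\beta)\frac{R^2}{1+R^2}$. Dropping the other points and using $R\ge R_0$,
\[
\frac1n\sum_i\chi(y_i)-1\ \ge\ (1-\eps)\frac{R_0^2}{1+R_0^2}-\eps-2\beta
\ =\ \frac{(1-2\eps)R_0^2-\eps}{1+R_0^2}-\gamma\ \ge\ \gamma .
\]
The last step uses $(1-2\eps)R_0^2-\eps\ge2\eta\eps$ and $1+R_0^2\le4/(1-2\eps)$. This is \eqref{eq:oracle}, and Lemma~\ref{lem:shrink} preserves the invariant. The number of rounds is polynomial.

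For the lower bound, put an $\eps$-fraction of the points at each of $\pm x$ and the rest at $0$. (If $\eps n$ is not an integer, round down and let $n\to\infty$.) Let $\tau=\eps/(1-\eps)$ and $x=1/\sqrt{\tau(1-\tau)}$. Removing either outer group leaves variance $1$ and mean $\pm\tau x=\pm\sqrt{\eps/(1-2\eps)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:replace}]
The surviving points form a fraction $p\ge1-\eps$ of the original set, so their covariance is at most $\frac{\sigma^2}{1-\eps}I$. Their indicator has variance $p(1-p)$. By Cauchy--Schwarz, their mean is within $\sigma\sqrt{(1-p)/p}\le\sigma\sqrt{\eps/(1-\eps)}$ of $\mu$. Apply Theorem~\ref{thm:cov} and the triangle inequality.
\end{proof}

Both results apply to independent inliers with mean $\mu$ and covariance at most $\sigma^2I$, by a standard truncation. For small $\zeta>0$, treat the inliers farther than $\sigma\sqrt d/\zeta$ from $\mu$ as outliers. Suppose $n\ge Cd\log(2d)/\zeta^4$. By Markov's inequality and the matrix Chernoff bound \cite{Tro}, with probability $0.99$ these points form an $O(\zeta^2)$ fraction. The remaining inliers have covariance at most $(1+O(\zeta))\sigma^2I$ and mean within $O(\zeta\sigma)$ of $\mu$.

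\section{General Gaussians and Exponential Families}

\subsection{From Error $\sqrt\eps$ to Error $\eps$}

\begin{lemma}[Refinement]\label{lem:refine}
Let $P_0$ be a $K$-subexponential law on $\R^D$ with $\E_0xx^\top\succeq I$, and let $dP_\theta\propto e^{\inner{\theta,x}}dP_0$. Suppose that
\[
\|\E_0x\|\le\sqrt\eps,\qquad\|\theta\|\le\sqrt\eps\le\frac1{4K}.
\]
Then $P_\theta$ is $4K$-subexponential.

Let $\lambda=48K^3$. Suppose that at least $(1-\eps)n$ of the points $x_1,\dots,x_n$ have norm at most $\Lambda$ and form a $(\lambda,\eps)$-typical set for $P_\theta$. Given a sampler for $P_0$, one can find $\wh\theta$ with $\|\wh\theta-\theta\|=O_K(\eps)$, with probability $0.99$, in time $O_K(1)\cdot\poly(n,D,\Lambda,1/\eps)$.
\end{lemma}

\begin{proof}
\emph{Linearizing the tilt.} Let $N=\E_0e^{\inner{\theta,x}}$. By Jensen's inequality and $e^s\le1+s+s^2e^{|s|}$, we have $e^{-\eps}\le N\le1+O_K(\eps)$. Cauchy--Schwarz gives $\E_\theta e^{|t|/(2K)}\le2/N\le4$, and the first claim follows by Jensen's inequality. Since $e^s\ge1+s$,
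\[
\frac{dP_\theta}{dP_0}(x)\ge1+\inner{\theta,x}-O_K(\eps)\qquad\text{for all }x.
\]
By \eqref{eq:psi}, $\E_0\psi$ and $\E_\theta\psi$ are $O_K(1)$. Using $\psi\ge0$ and typicality,
\[
\frac1n\sum_i\psi(x_i)\ge(1-\eps)(\E_\theta\psi-\eps)\ge\E_0\big[\psi\cdot(1+\inner{\theta,x})\big]-O_K(\eps).
\]
Let $a\ne\theta$ be a current guess, $v=\theta-a$ and $u=v/\|v\|$. Subtract $1$ from both sides and use $|\inner{\theta,\E_0x}|\le\eps$. For a constant $C_K$, we get
\begin{equation}\label{eq:linear}
\frac1n\sum_i\big(\psi(x_i)-1\big)-\E_0\big[(\psi-1)(1+\inner{a,x})\big]\ \ge\ \|v\|\,\E_0[t(\psi-1)]-C_K\eps .
\end{equation}

\emph{The signal.} Let $\kappa=12K^3$, so that $\lambda=4\kappa$. Every unit projection of $P_0$ has third absolute moment at most $\kappa$. As $q$ is a convex combination of squared unit projections, $\E_0q^{3/2}\le\kappa$. H\"older's inequality then gives $\E_0[t^2\sqrt q]\le\kappa$ and $\E_0[|t|q]\le\kappa$. Using $w\le\lambda+\sqrt q$ and $\E_0t^2\ge1$,
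\[
\E_0\frac{t^2}w\ \ge\ \frac{(\E_0t^2)^2}{\E_0[t^2w]}\ \ge\ \frac1{\lambda+\kappa}.
\]
Therefore
\[
\E_0[t(\psi-1)]=\E_0\frac{t^2}w+\E_0\frac{t^3-tq}{2w^2}\ \ge\ \frac1{5\kappa}-\frac{\kappa}{\lambda^2}\ \ge\ \frac1{8\kappa}.
\]

\emph{The algorithm.} Reset to $0$ all points of norm above $\Lambda$. This leaves the typical set unchanged, so \eqref{eq:linear} still holds. By \eqref{eq:psi}, the left side of \eqref{eq:linear} equals $\inner{g,u}+\inner{A,uu^\top-M}$, where
\[
g=\frac1n\sum_i\frac{x_i}{w(x_i)}-\E_0\Big[(1+\inner{a,x})\frac xw\Big],\qquad
A=\frac1n\sum_i\frac{x_ix_i^\top}{2w(x_i)^2}-\E_0\Big[(1+\inner{a,x})\frac{xx^\top}{2w^2}\Big].
\]
For $\|a\|\le1$, the entries inside these expectations have variance $O_K(1)$. So the sampler lets us estimate $g$ and $A$ within $\eps/3$ in polynomial time, in all calls simultaneously with probability $0.99$. We use these estimates as the oracle.

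Start from $a=0$ and $R=\sqrt\eps$. While $R>16\kappa(C_K+2)\eps$, run \textsc{Shrink} with $\beta=1/2$ and $\gamma=\eps$, and update $a\leftarrow a+z$ and $R\leftarrow(1-\alpha^2/2)R$. If $\|v\|>R/2$, the right side of \eqref{eq:linear} is at least $2\eps$, so the estimates satisfy \eqref{eq:oracle}. By Lemma~\ref{lem:shrink}, $\|\theta-a\|\le R$ throughout, and in particular $\|a\|\le1$. After polynomially many rounds we return $a$.
\end{proof}

\subsection{Arbitrary Gaussians}

We use two known results. First, from $\tilde O(d^2/\eps^2)$ samples with an $\eps$-fraction corrupted, a polynomial-time algorithm finds, with probability $0.99$, a Gaussian within total variation distance $O(\eps\log^{3/2}\frac1\eps)$ of the true one \cite{DKK16}. Second, if the distance $\tau$ between $N(\mu',\Sigma')$ and $N(0,I)$ is below an absolute constant, then $\|\mu'\|+\|\Sigma'-I\|_F=O(\tau)$ \cite{AAL}.

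\begin{proof}[Proof of Theorem~\ref{thm:tv}]
We may assume that $\eps$ is below a small constant. Run the algorithm of \cite{DKK16}, and apply the affine map that sends its output to $N(0,I)$. This sends $N(\mu,\Sigma)$ to some $N(\mu',\Sigma')$. Map each point further by
\[
T(x)=\Big((x_i)_i,\ \big(\tfrac{x_i^2-1}{\sqrt2}\big)_i,\ (x_ix_j)_{i<j}\Big)\in\R^D,\qquad D=O(d^2).
\]
Let $P_0$ be the law of $T(Z)$ for $Z\sim N(0,I)$. It has mean zero and identity covariance. By Gaussian hypercontractivity it is $K$-subexponential for an absolute constant $K$. The density of $N(\mu',\Sigma')$ with respect to $N(0,I)$ is proportional to $e^{\inner{\theta,T(x)}}$, where
\[
\|\theta\|^2=\|\Sigma'^{-1}\mu'\|^2+\tfrac12\|I-\Sigma'^{-1}\|_F^2=O\big(\eps^2\log^3\tfrac1\eps\big)\le\eps .
\]

The affine map depends on the data, so typicality needs an argument. Write the original inliers as $\mu+\Sigma^{1/2}Z_i$. The coordinates of $T$, together with $1$, form an orthonormal basis of the polynomials of degree at most two. So the mapped inliers equal $WT(Z_i)+v$ for some $W$ and $v$, and $WW^\top+vv^\top$ is the second moment matrix of $P_\theta$. Since $P_\theta$ is $4K$-subexponential, $\|W\|_{\rm op}$ and $\|v\|$ are $O(1)$. Lemma~\ref{lem:typical}, applied to $T(Z)$, covers all such maps at once. Thus the mapped inliers are $(\lambda,\eps)$-typical for $P_\theta$ with probability $0.99$. With probability $0.99$ their norms are $O(\sqrt{nD})$, by Markov's inequality.

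Lemma~\ref{lem:refine} now gives $\wh\theta$ with $\|\wh\theta-\theta\|=O(\eps)$. As $\|\wh\theta\|$ is small, it is the natural parameter of a Gaussian. The covariance of $T$ is $O(1)\cdot I$ along the segment from $\theta$ to $\wh\theta$, so the two Gaussians have KL divergence $O(\eps^2)$. Apply Pinsker's inequality and undo the affine map.
\end{proof}

\subsection{Exponential Families}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $\Psi$ be the log-partition function. On $\Theta$ we have $\nabla\Psi(a)=\E_ax$ and $I\preceq\nabla^2\Psi(a)\preceq O(K^2)I$.

For covariance at most $\sigma^2I$, the filter of \cite{DKK17} estimates the mean within $O(\sigma\sqrt\eps)$, in polynomial time, from $\tilde O(D/\eps)$ corrupted samples and with any desired constant probability. It gives $\wh m$ with $\|\wh m-\E_\theta x\|=O(K\sqrt\eps)$.

The function $\Psi(a)-\inner{a,\wh m}$ is $1$-strongly convex, and its gradient at $\theta$ has norm $O(K\sqrt\eps)$. So its minimizer $a^*$ over $\Theta$ is within $O(K\sqrt\eps)$ of $\theta$. The sampler provides unbiased gradients with second moment at most $V=\poly(K,D,\Delta)$. After $j$ steps, projected stochastic gradient descent has $\E\|a_j-a^*\|^2\le4V/j$ \cite{RSS}. In polynomial time we thus find $a\in\Theta$ with $\|a-\theta\|=O_K(\sqrt\eps)$, with probability $0.99$.

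Subtract $\wh m$ from all points, and take as base law that of $x-\wh m$ under $P_a$. It is $O(K)$-subexponential, its second moment matrix is at least $I$, and its mean has norm $O_K(\sqrt\eps)$. Its tilt by $\theta-a$ is the law of $x-\wh m$ under $P_\theta$. The shifted inliers are typical for this law by Lemma~\ref{lem:typical}, applied to $x-\E_\theta x$. Their norms are $O_K(\sqrt{nD})$ by Markov's inequality. Lemma~\ref{lem:refine}, with $\eps$ multiplied by a constant depending on $K$, estimates $\theta-a$ within $O_K(\eps)$.
\end{proof}

\section{Typical Samples}\label{app:typical}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Evaluate $t$, $q$ and $\psi$ at $WX+v$. Let $\ell=C\log(2(K+1/\lambda)/\gamma)$ for a large constant $C$, and define
\[
U=2+\frac{K^4\ell^2}{\lambda^2},\qquad E=\{\|X\|\le K\ell\sqrt D\},\qquad\tilde\psi=\mathbf 1_E\min\{\psi,U\}\le\psi .
\]
By Minkowski's inequality, the $L^p$ norm of $\|X\|$ is $O(Kp\sqrt D)$ for $p\ge2$. That of $t$ is $O(K^2p)$. By \eqref{eq:psi}, $\tilde\psi\ne\psi$ only if $E$ fails or $|t|>K^2\ell$, which has probability $e^{-\Omega(\ell)}$. Cauchy--Schwarz gives $\E\tilde\psi\ge\E\psi-\gamma/2$. It remains to bound the deviation of the empirical average of $\tilde\psi$ by $\gamma/2$, uniformly over $u,M,W,v$.

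Where $\psi\le U$, the ratio $y=t/w$ is $O(\sqrt U)$. Moreover
\[
\partial_t\psi=\frac{1+y}w,\qquad\partial_q\psi=-\frac{y(1+y)}{2w^2}-\frac{\lambda^2}{2w^4}.
\]
So $\min\{\psi,U\}$ is an $O(U(1+\lambda^{-2}))$-Lipschitz function of $(t,q)\in\R\times[0,\infty)$. We also have
\[
t=\inner{W^\top u,X}+\inner{u,v},\qquad q=\inner{W^\top MW,XX^\top}+2\inner{W^\top Mv,X}+v^\top Mv,
\]
where $W^\top MW\succeq0$ has trace at most $K^2$.

Let $\tilde X_i$ equal $X_i$ if $\|X_i\|\le K\ell\sqrt D$ and $0$ otherwise, and let $s_i$ be independent uniform signs. By symmetrization and the vector contraction inequality \cite{Mau}, the expected uniform deviation is at most
\[
O\big(U(1+\lambda^{-2})K^2\big)\cdot\Big(\E\Big\|\frac1m\sum_is_i\tilde X_i\tilde X_i^\top\Big\|_{\rm op}+\E\Big\|\frac1m\sum_is_i\tilde X_i\Big\|+\frac1{\sqrt m}\Big).
\]
The middle term is $O(K\sqrt{D/m})$. The matrices $\tilde X_i\tilde X_i^\top$ have norm at most $K^2\ell^2D$ and expectation at most $O(K^2)I$. By the matrix Bernstein inequality \cite{Tro}, the first term is
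\[
O\Big(K^2\ell\sqrt{\frac{D\log2D}m}+K^2\ell^2\,\frac{D\log2D}m\Big).
\]
Finally, by the bounded differences inequality, with probability $1-\delta$ the uniform deviation exceeds its expectation by at most $U\sqrt{\log(1/\delta)/m}$. For $m$ as in the statement, the total is at most $\gamma/2$.
\end{proof}

\section{Geometry Results and the Multivariate Median}\label{app:geometry}

Let $\omega$ be the uniform probability measure on the unit sphere $S^{d-1}$, and let $\nu$ be a measure on it of total mass at most $1$. Call a unit vector $u$ \emph{heavy} for $\nu$ if there is a nondecreasing function $f\ge0$ with
\[
\nu(dz)\ge f(\inner{u,z})\,\omega(dz)\qquad\text{and}\qquad\int_{\inner{u,z}>0}f(\inner{u,z})\,\omega(dz)>\frac12 .
\]

\begin{lemma}\label{lem:heavy}
The origin is not a convex combination of heavy vectors.
\end{lemma}

\begin{proof}
The case $d=1$ is immediate. For $d\ge2$, suppose that the origin is a convex combination of distinct heavy vectors $u_1,\dots,u_k$, with functions $f_1,\dots,f_k$. The Voronoi cells
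\[
C_j=\{z\in S^{d-1}:\inner{u_j,z}\ge\inner{u_l,z}\text{ for all }l\}
\]
cover the sphere, have positive measure, and overlap in $\omega$-null sets. By our assumption $\max_l\inner{u_l,z}\ge0$ for all $z$, so $C_j$ lies in the closed hemisphere around $u_j$. It is also the intersection of the sphere with a convex cone containing $u_j$.

Hence each meridian from $u_j$ meets $C_j$ in an initial arc of length at most $\pi/2$. Along a meridian, $f_j(\inner{u_j,z})$ is nonincreasing. Integrating in polar coordinates around $u_j$, its average over $C_j$ is at least its average over the hemisphere, which exceeds $1$. This gives the contradiction
\[
1\ \ge\ \sum_j\int_{C_j}f_j(\inner{u_j,z})\,\omega(dz)\ >\ \sum_j\omega(C_j)=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:median}]
In both models, $F$ is continuous and concave on $[0,\infty)$, equals $1/2$ at $0$, and tends to $1$. So it is strictly increasing while below $1$, and $b=F^{-1}(\frac1{2(1-\eps)})$ is well defined.

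Fix a distribution $Q$. Each way of writing $Q=(1-\eps)P+\eps H$, with $P$ in the model and $\eps<1/2$, determines a closed ball with center $\mu$ and radius $b$. We show that all these balls have a common point, and take $\operatorname{med}(Q)$ to be such a point.

By compactness it suffices to consider finitely many balls. Let $a$ minimize $\max_j(\|a-\mu_j\|-b_j)$, and suppose that the minimum is positive. For each $j$ attaining the maximum, write $\mu_j-a=R_ju_j$ with $u_j$ a unit vector and $R_j>b_j$. By optimality of $a$, the origin is a convex combination of these $u_j$. We exhibit a measure $\nu$ for which all of them are heavy, contradicting Lemma~\ref{lem:heavy}.

\emph{Location.} Let $\nu$ be the image of $Q$ under $x\mapsto(x-a)/\|x-a\|$, discarding any mass at $a$. If the noise density of $P_j$ is $p_j(\|\xi\|)$, the image of $P_j$ has density proportional to
\[
\int_0^\infty p_j(\|rz-R_ju_j\|)\,r^{d-1}\,dr .
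\]

\emph{Regression.} Let $\nu$ be the image of $Q$ under $(x,y)\mapsto\operatorname{sign}(y-\inner{a,x})\,x/\|x\|$, discarding any mass where this is not a unit vector. By symmetry of $x$ and $\xi$, the image of $P_j$ has density
\[
2\Pr\big[\xi<R_j\|x\|\inner{u_j,z}\big].
\]

In both cases the density is nondecreasing in $\inner{u_j,z}$, and it gives mass $F_j(R_j)$ to the hemisphere around $u_j$. Since $Q\ge(1-\eps_j)P_j$ and $(1-\eps_j)F_j(R_j)>1/2$, the vector $u_j$ is heavy.

For the lower bound, let $P_\pm$ be the laws with $\mu=\pm be_1$. By symmetry and unimodality, the measure $\max\{P_+,P_-\}$ has total mass $2F(b)=1/(1-\eps)$. So $(1-\eps)\max\{P_+,P_-\}$ is a contamination of both, and every estimate is at distance at least $b$ from one of $\pm be_1$.
\end{proof}

\end{document}
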